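\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\kk}{\mathbf k}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathbf A}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\Fb}{\overline{\mathbf F}_p}
\newcommand{\G}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\an}{an}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Strong rigidity of periodic points in positive characteristic]{Strong rigidity of periodic points for affine surfaces in positive characteristic}
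\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Abboud, two loxodromic automorphisms of a normal affine surface with a Zariski dense set of common periodic points have all their periodic points in common. We classify these pairs in characteristic $p>0$. Either they have a common iterate, or they finitely cover a pair defined over a finite field, or the surface is a cyclic quotient of $\G_a^2$ and iterates lift to additive automorphisms satisfying a linear relation over $\Fp$. Drinfeld modules show that the last case occurs, already for H\'enon maps.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Loxodromic automorphisms}
In this paper $\kk$ is an algebraically closed field of characteristic $p>0$ and $S$ is a normal affine surface over $\kk$. Take an ample divisor $H$ on a projective completion of $S$. The first dynamical degree of $f\in\Aut(S)$ is the growth rate $\lambda_1(f)=\lim_n((f^n)^*H\cdot H)^{1/n}$, and $f$ is \emph{loxodromic} when $\lambda_1(f)>1$. Its set of periodic points $\Per(f)\subset S(\kk)$ is then Zariski dense \cite{Xie}. We say that $f$ and $g$ have a \emph{common iterate} if $f^N=g^M$ for some nonzero integers $N,M$.

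\subsection{Pairs with the same periodic points}
Abboud proved in \cite{AbbR} that, over any field, two loxodromic automorphisms $f,g$ with $\Per(f)\cap\Per(g)$ Zariski dense satisfy $\Per(f)=\Per(g)$. This does not say which pairs occur. In characteristic zero he conjectured \emph{strong rigidity}: $f$ and $g$ have a common iterate, except on quotients of $\G_m^2$. Dujardin and Favre \cite{DF} had proved this for H\'enon maps over number fields. Complex H\'enon maps and certain Markov surfaces are treated in \cite{AbbR,AbbM}, uniform bounds in families in \cite{AZ}, and a projective analogue in \cite{CD}.

In positive characteristic we know of no description of these pairs, even on the affine plane. We give one for all normal affine surfaces. It involves two exceptional families.

\begin{dfn}
Let $f,g\in\Aut(S)$.
\begin{enumerate}
\item The pair is of \emph{constant type} if there are a normal affine surface $S_0$ over $\Fb$, automorphisms $f_0,g_0$ of $S_0$, and a finite surjective morphism $S\to S_0\times_{\Fb}\kk$ that semiconjugates $f$ to $f_0$ and $g$ to $g_0$.
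\item The pair is of \emph{additive type} if $S$ is the quotient of $\G_a^2$ by a diagonal cyclic group of order prime to $p$, and nontrivial iterates of $f,g$ lift to group automorphisms $\tilde f,\tilde g$ of $\G_a^2$ such that
\begin{equation}\label{eq:relation}
\sum_{i,j\geq0}c_{ij}\,\tilde g^{\,i}\circ\tilde f^{j}=0
\end{equation}
for finitely many coefficients $c_{ij}\in\Fp$, not all zero.
\end{enumerate}
\end{dfn}

\begin{bigthm}\label{A}
Let $f,g$ be loxodromic automorphisms of a normal affine surface over an algebraically closed field of characteristic $p>0$. The following are equivalent.
\begin{enumerate}
\item $\Per(f)\cap\Per(g)$ is Zariski dense.
\item $\Per(f)=\Per(g)$.
\item $f$ and $g$ have a common iterate, or $(f,g)$ is of constant type, or $(f,g)$ is of additive type.
\end{enumerate}
\end{bigthm}

The equivalence of (1) and (2) is Abboud's theorem, on which we rely. Our contribution is (3). The torus $\G_m^2$ needs no separate mention, as it falls under constant type. In that type we do not claim that $S$ itself descends to $\Fb$. We do not treat characteristic zero.

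In dimension one, additive polynomials are known to be exceptional for related unlikely intersection problems \cite{Ghi,CGLN}. Rigidity of non-archimedean Julia sets of polynomials is studied in \cite{GY}, in residue characteristic zero.

\subsection{The counterexample of Drinfeld modules}
Let $q>1$ be a power of $p$, let $t\in\kk$ be transcendental, and put $\phi(y)=ty+y^q$. The H\'enon maps
\[
f(x,y)=(y,\;x+\phi(y)),\qquad g(x,y)=(y,\;x+\phi(y)+y)
\]
belong to $\mathrm{GL}_2(\Fp[\phi])$. They satisfy $g-g^{-1}=f-f^{-1}+1$, so the pair is of additive type. Their periodic points are the pairs of torsion points of the Carlitz module $\phi$. They have no common iterate, because they do not commute while the centraliser of a nonscalar $2\times2$ matrix is commutative. The multipliers of $f$ at the origin are transcendental, so the pair is not of constant type (Lemma \ref{l:mult}). Strong rigidity therefore fails for non-isotrivial H\'enon maps of every degree which is a power of $p$.

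\subsection{Strong rigidity of periodic points}
For all other degrees we obtain the following.

\begin{bigthm}\label{B}
Let $f,g\in\Aut(S)$ be loxodromic. Assume that $\lambda_1(f)$ is not a power of $p$, or that $S$ is not a cyclic quotient of $\A^2$. Assume also that $f$ has a smooth periodic point with a multiplier outside $\Fb$. Then $\Per(f)\cap\Per(g)$ is Zariski dense if and only if $f$ and $g$ have a common iterate.
\end{bigthm}

\subsection{Plan of the paper}
In \S\ref{s:deg} we attach to each rational function a \emph{polynomial part}, in the manner of Faber polynomials in one complex variable. In \S\ref{s:heights} we show that this operation does not increase norms, and we deduce criteria for constant type. In \S\ref{s:tame} we apply them to B\"ottcher functions, when $\lambda_1(f)$ is not a power of $p$. As in \cite{DF} we compare Green functions along the Julia set of one of the maps, and as in \cite{CD} we use the whole group $\langle f,g\rangle$.

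When $\lambda_1(f)$ is a power of $p$ the limit defining the B\"ottcher function need not exist. We then use the theory of Blanc and Dubouloz (\S\ref{s:chains}) to write the dynamics as a recurrence, which is asymptotically additive at a certain scale. In \S\ref{s:wild} a counting argument yields a linear relation that holds below this scale. If its remainder is nonzero the pair is of constant type, and otherwise it is of additive type. The theorems are proved in \S\ref{s:proofs}.

\section{Degree at infinity and polynomial parts}\label{s:deg}
Until the end of \S\ref{s:wild} we assume $S\not\simeq\G_m^2$. Let $f$ be loxodromic, and put $\lambda=\lambda_1(f)$ and $R=\OO(S)$. A \emph{$1$-unit} at a point is a function that is regular there with value $1$.

\begin{prop}[{\cite{AbbE}; see \cite[\S8 and \S10]{AbbR}}]\label{p:completion}
The map $f$ has no invariant curve. After replacing $f$ by an iterate, there is a completion $X$ of $S$, smooth along its simple normal crossing boundary $\partial X$, with two distinct points $o_\pm\in\partial X$ such that the following hold.
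\begin{enumerate}
\item $f^{\pm1}$ is regular on $X\setminus\{o_\mp\}$ and sends $\partial X\setminus\{o_\mp\}$ to $o_\pm$, where its differential vanishes.
\item If $\lambda\in\Z$, then $\partial X$ is smooth at $o_+$ with equation $z=0$, and we put $M=\lambda$. Otherwise its equation is $z_1z_2=0$, and there is $M\in\mathrm{SL}_2(\Z)$ with positive entries and spectral radius $\lambda$. For $m$ in $\Z$, resp.\ $\Z^2$, the function $z^m\circ f$ is $z^{Mm}$ times a $1$-unit. The same holds for $f^{-1}$ at $o_-$.
\item There is an effective $\R$-divisor $\theta$ with support $\partial X$ such that $f^n_*\theta=\lambda^n\theta$ for $n\geq0$.
\end{enumerate}
\end{prop}

\subsection{The degree}
\begin{lemme}\label{l:monomial}
Let $\Phi\in\kk(S)^\times$. For large $n$, $\Phi\circ f^n$ is a monomial $cz^m$ times a $1$-unit at $o_+$. If $\Phi\in R$ has poles of order at most $N$ on $X$, this holds for $n\geq C\log(2N)$, with $C$ independent of $\Phi$.
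\end{lemme}
\begin{proof}
Near $o_+$ we have $f^*\partial X\geq2\partial X$. So if $D\subset S$ is a curve and the closure of $f^{-n}(D)$ contains $o_+$, then $\overline D\cdot\partial X\geq2^n$. Apply this to the zeros and poles of $\Phi$ in $S$.
\end{proof}

Let $\deg$ be a linear form on the exponents that is negative on the basis vectors and satisfies $\deg(Mm)=\lambda\deg(m)$. With the notation of the lemma, put
\[
\deg\Phi=\lambda^{-n}\deg(m),\qquad\lc(\Phi)=c.
\]
We have $\deg\Phi\leq0$ exactly when $\Phi\circ f^n$ is regular at $o_+$ for large $n$. Hence $\nu_+=-\deg$ is a valuation with residue field $\kk$. It is the eigenvaluation of \cite{AbbE}. We have $\deg(\Phi\circ f)=\lambda\deg\Phi$ and $\lc(\Phi\circ f)=\lc(\Phi)$. An element $P\in R$ of degree $\leq0$ is constant, since $P\circ f^n$ is eventually regular on $X\setminus\{o_-\}$.

Let $\nu_-$ be the valuation attached to $f^{-1}$. We compare valuations up to positive factors. Let $\mu$ be a semivaluation on $R$ centred at infinity. If $f^n_*\mu$ is centred at $o_-$ for all $n\geq0$, then $\mu$ dominates the valuation ring of $\nu_-$, so $\mu=\nu_-$. Thus
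\begin{equation}\label{eq:escape}
\mu\neq\nu_-\ \Longrightarrow\ f^n_*\mu\text{ is centred at }o_+\text{ for large }n,\text{ and }\mu(P\circ f^n)\to-\infty\text{ for }P\in R\setminus\kk.
\end{equation}
In particular $\nu_\pm$ are the only valuations at infinity fixed by $f$. They are not divisorial.

\subsection{Polynomial parts}
\begin{lemme}\label{l:faber}
For each $\Phi\in\kk(S)$ there is a unique $[\Phi]\in R$ with $\deg(\Phi-[\Phi])<0$.
\end{lemme}
\begin{proof}
Uniqueness is clear. Since $f$ contracts the support of an ample divisor, $X$ has negative Kodaira dimension. Since $\lambda>1$, it is not ruled over a curve of positive genus. So $X$ is rational, and $H^1(X,\OO_X)=0$ by normality.

After composing with an iterate of $f$, we may assume that near $o_+$ the function $\Phi$ is a section of $\OO(\lfloor a\theta\rfloor)$, for some $a>0$. Choose $n$ with $\lfloor a\lambda^{-n}\theta\rfloor=0$. Write $f^n=\pi_2\circ\pi_1^{-1}$, where $\pi_1:Y\to X$ is a sequence of blow-ups above $o_-$, and put $L=\lfloor a\lambda^{-n}\pi_1^*\theta\rfloor$.

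Let $\pi$ be one point blow-up with exceptional curve $E$, and $D$ an $\R$-divisor with simple normal crossings. Then $\lfloor\pi^*D\rfloor-\pi^*\lfloor D\rfloor$ is $0$ or $E$, so $\lfloor\pi^*D\rfloor$ and $\lfloor D\rfloor$ have the same cohomology. Therefore $H^1(Y,L)=H^1(X,\OO_X)=0$.

Now $\pi_{2*}L=\lfloor a\theta\rfloor$. So $\mathcal J=\pi_{2*}\OO(L)$ is a subsheaf of finite colength of $\OO(\lfloor a\theta\rfloor)$, and $H^1(X,\mathcal J)=0$ by the Leray spectral sequence. Hence there is $P\in R$ with $\Phi-P\in\mathcal J_{o_+}$. As $L$ vanishes near $\pi_1^{-1}(o_+)$, the function $(\Phi-P)\circ f^n$ is regular at $o_+$. It remains to add a constant to $P$.
\end{proof}

\section{Heights of regular functions}\label{s:heights}
\subsection{Places and invariant compact sets}
Until the end of \S\ref{s:wild}, $f$ and $g$ are loxodromic, $\Per(f)\cap\Per(g)$ is Zariski dense, and $\Gamma=\langle f,g\rangle$. Everything is defined over a finitely generated field $F$. We assume that $F$ is infinite, since otherwise the pair is of constant type. Periodic points are algebraic over $F$, so we may take $\kk=\overline F$. We replace $F$ by a finite extension whenever needed.

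A \emph{place} $v$ is a prime divisor on a fixed normal projective model of $F$, and $|a|_v=e^{-\deg(v)\operatorname{ord}_v(a)}$. The product formula holds. The associated Weil height vanishes only at points defined over $\Fb$. If $C_v=1$ for almost all $v$, then $\{a\in F:|a|_v\leq C_v\text{ for all }v\}$ is finite.

In the Berkovich space $S_v^{\an}$, let $K_v$ be the set of points with relatively compact two-sided $f$-orbit, and $K_v^-$ the set of points with relatively compact backward orbit.

\begin{thm}[{\cite[\S11 and \S12.2]{AbbR}}]\label{t:abboud}
We have $\Per(f)=\Per(g)$. For every place $v$, the set $K_v$ is compact and is the same for $f$ and for $g$.
\end{thm}

Put $\cP=\Per(f)$ and $\|P\|_v=\sup_{K_v}|P|$. These norms are ultrametric and $\Gamma$-invariant, and $\|P\|_v\leq1$ for almost all $v$. The $\Gamma$-orbit of a point of $\cP$ is bounded at every place, hence finite. By Theorem \ref{t:abboud}, \emph{every loxodromic element of $\Gamma$ has the same sets $\cP$ and $K_v$}, so any of them can play the role of $f$.

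We use the following facts from \cite[\S11]{AbbR}. The set $K_v^-\cup\{o_+\}$ is compact, and its complement in $X_v^{\an}$ is the basin of $o_-$ for $f^{-1}$. It follows that
\begin{equation}\label{eq:attr}
\begin{gathered}
\text{if }Z\subset X_v^{\an}\setminus\{o_-\}\text{ is compact, every neighbourhood of }K_v^-\cup\{o_+\}\\
\text{contains }f^j(Z)\text{ for large }j.
\end{gathered}
\end{equation}
The Green function $G\geq0$ of $f$ is continuous, $G\circ f=\lambda G$, and $K_v=K_v^-\cap\{G=0\}$. On a small invariant bidisc at $o_+$ we have, after normalising $G$,
\begin{equation}\label{eq:GH}
\log|z^m|=\deg(m)\,G+\deg'(m)\,H.
\end{equation}
The last term is absent if $\lambda\in\Z$. Otherwise $\deg'$ is a nonzero linear form with $\deg'\circ M=\lambda^{-1}\deg'$, and \eqref{eq:GH} defines a function $H$ with $H\circ f=\lambda^{-1}H$.

Put $K_v^-(r)=K_v^-\cap\{G>r\}$. This set shrinks to $o_+$ as $r\to\infty$. For almost all $v$ the data of Proposition \ref{p:completion} have good reduction. Then $K_v^-(0)$ lies in the residue bidisc of $o_+$, because the other non-integral points are attracted to $o_-$. Consequently, if $\lambda\in\Z$ and $\Phi\in F(S)^\times$, there are numbers $r_v(\Phi)\geq0$, almost all zero, such that
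\begin{equation}\label{eq:exact}
|\Phi\circ f^n|=|\lc\Phi|_v\,e^{\lambda^n\deg(\Phi)G}\quad\text{on }K_v^-(\lambda^{-n}r_v(\Phi)).
\end{equation}

\subsection{A maximum principle}
Let $\cK$ be the perfect closure of $F(S)$. Linear spans in $\cK$ are taken over the perfect closure of $F$ unless stated otherwise. The maps $\deg$, $\lc$ and $[\,\cdot\,]$ extend to $\cK$ and to its completion $\widehat\cK$ for $\nu_+$. By uniqueness, $[\,\cdot\,]$ takes values in the perfect closure of $F[S]$. An element of $\cK$ is called regular at a point if one of its $p^i$-th powers is.

\begin{lemme}\label{l:max}
Let $r>0$. Suppose that $\Phi\in\cK$ is regular on $K_v^-\cap\{G\geq r\}$ and that $|\Phi|\leq C$ on $K_v^-\cap\{G=r\}$. Then
\begin{enumerate}
\item $|\Phi|\leq Ce^{\deg(\Phi)(G-r)}$ on $K_v^-(r)$;
\item $\|[\Phi]\|_v\leq C$.
\end{enumerate}
\end{lemme}
\begin{proof}
Taking a $p^i$-th power and composing with an iterate of $f$, we may assume that $\Phi$ is a rational function which is a monomial times a unit at $o_+$. Fix $s\in K_v^-$, $C'>C$ and $\delta>0$.

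Choose $B\in F[S]$ tending to infinity at $o_-$, and a bound $C_0$ for $|B|$ on the backward orbit of $s$. The closure $Z$ of $\{|B|\leq C_0\}$ avoids $o_-$. Over a complete algebraically closed field where $s$ is rational, let $L_j$ be the smooth projective model of a component of $\{B=B(f^{-j}s)\}$ through $f^{-j}s$. We map $L_j$ to $X$ by $f^j$ and pull back all functions. The image contains $s$ and lies in $f^j(Z)$.

By \eqref{eq:attr}, for large $j$ the function $\Phi$ is regular on the affine part of $L_j\cap\{G\geq r\}$, and $|\Phi|<C'$ on $L_j\cap\{G=r\}$. The branches at infinity of $L_j$ are sent to $o_+$ by $f$. So, for large $j$, both $\Phi-[\Phi]$ and $|\Phi|e^{-(\deg\Phi+\delta)G}$ tend to $0$ along them. When $\lambda\notin\Z$, this last point uses $H=O(G)$ in \eqref{eq:GH}.

We use potential theory on $L_j^{\an}$ \cite{Thu}. The function $G$ is harmonic where it is positive. The maximum principle for $\log|\Phi|-(\deg\Phi+\delta)(G-r)$ on $\{G>r\}$ gives (1), after letting $C'\to C$ and $\delta\to0$.

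For (2), put $P=[\Phi]$. Define $\psi=\log\max(|P|,C')$ on $\{G\leq r\}$ and $\psi=\log\max(|P-\Phi|,C')$ on $\{G\geq r\}$. The two formulas agree near $\{G=r\}$, by the ultrametric inequality. So $\psi$ is subharmonic on the projective curve $L_j^{\an}$, hence constant. Its value at infinity is $\log C'$. Thus $|P(s)|\leq C'$ if $s\in K_v$.
\end{proof}

Taking $\Phi=1$ in (2) shows that $K_v^-$ meets every level of $G$. Letting $r\to0$ in (1) and using \eqref{eq:exact}, we get the following.

\begin{cor}\label{c:BW}
For $P\in F[S]$ we have $|P|\leq\|P\|_v\,e^{\deg(P)G}$ on $K_v^-$. If $\lambda\in\Z$, then $|\lc P|_v\leq\|P\|_v$. In that case $\lc$ takes finitely many values on the $\Fp$-span of the orbit $\{P\circ\gamma:\gamma\in\Gamma\}$.
\end{cor}

\subsection{Criteria for constant type}
Let $R_0=\{P\in R:P(\cP)\subset\Fb\}$.

\begin{lemme}\label{l:R0}
If $R_0\neq\Fb$, then $(f,g)$ is of constant type.
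\end{lemme}
\begin{proof}
The ring $R_0$ is normal and $\Gamma$-invariant. The map $R_0\otimes_{\Fb}\kk\to R$ is injective because $\cP$ is dense. Let $P\in R_0$ be nonconstant. For large $n$, the function $P_\pm=P\circ f^{\pm n}$ tends to infinity along $\partial X\setminus\{o_\mp\}$. So $R$ is finite over $\kk[P_+,P_-]$, and $R_0$ is finite over $\Fb[P_+,P_-]$. Take $S_0=\operatorname{Spec}R_0$.
\end{proof}

\begin{prop}\label{p:small}
Let $P_i$ be nonconstant elements of the perfect closure of $F[S]$ that span a finite-dimensional space. If $\limsup_i\sum_v\log\|P_i\|_v\leq0$, then $R_0\neq\Fb$.
\end{prop}
\begin{proof}
After taking a fixed $p^k$-th power we have $P_i\in R$. The $\kk$-span $W$ of $\{P_i:i\geq i_0\}$ does not depend on $i_0$ once $i_0$ is large. Let $Z\subset\cP$ be a finite set such that the evaluation $W\to\kk^Z$ is injective. The Weil height of $(P_i(s))_{s\in Z}$ is at most $\sum_v\log\|P_i\|_v$. So the image of $W$ has bases of arbitrarily small height. Its Pl\"ucker point has height zero, and it is defined over $\Fb$.

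Hence $\{P\in W:P(Z)\subset\Fb\}$ has dimension $\dim W$ over $\Fb$. It can only shrink as $Z$ grows, so it does not depend on $Z$ and lies in $R_0$.
\end{proof}

\begin{prop}\label{p:decay}
Assume $\lambda\in\Z$. Let $\Phi_i\in\cK$ have a common degree $-\kappa<0$ and span a finite-dimensional space modulo $\{\deg<-2\kappa\}$. Suppose that $\Phi_i$ is regular and bounded by $C_{i,v}$ on $K_v^-(r_{i,v})$, where the finite sums $\sum_vr_{i,v}$ and $\sum_v\log C_{i,v}$ tend to $0$. Then $R_0\neq\Fb$.
\end{prop}
\begin{proof}
Choose $A\in\cK$ with $\deg A=\kappa$ and $\lc A=1$. Put
\[
\Psi_{n,i}=(A\circ f^n)\,\Phi_i^{\lambda^n-1}=A\cdot\frac{A\circ f^n}{A^{\lambda^n}}\cdot(A\Phi_i)^{\lambda^n-1}.
\]
This function has degree $\kappa$. The middle factor is a product of functions $U\circ f^j$, where $U=(A\circ f)/A^\lambda$, and $U\circ f^j\to1$ in $\widehat\cK$. So all the $\Psi_{n,i}/A$ lie in one finitely generated subalgebra of $\{\deg\leq0\}/\{\deg<-\kappa\}$. It has finite dimension, since each element is a constant plus a nilpotent. Thus the $[\Psi_{n,i}]$ are nonconstant and span a finite-dimensional space.

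By Lemma \ref{l:max}(1) and \eqref{eq:exact}, we have $|\Psi_{n,i}|\leq(C_{i,v}e^{\kappa r_{i,v}})^{\lambda^n-1}e^{\kappa G}$ on $K_v^-(r_{i,v}+\lambda^{-n}r_v(A))$. Lemma \ref{l:max}(2) now gives
\[
\limsup_i\sum_v\log\|[\Psi_{n,i}]\|_v\leq\kappa\lambda^{-n}\sum_vr_v(A).
\]
Let $n\to\infty$ and apply Proposition \ref{p:small}.
\end{proof}

\subsection{Moving the eigenvaluations}
\begin{lemme}\label{l:move}
If $f$ and $g$ have no common iterate, some iterate $g_1$ of $g$ sends $\{\nu_+,\nu_-\}$ to a disjoint set.
\end{lemme}
\begin{proof}
Otherwise a nontrivial iterate of $g$ fixes $\nu_+$ or $\nu_-$. After passing to inverses, $f$ and $g$ have the same valuation $\nu_+$. In the hyperbolic space of Picard--Manin classes, the rays $(f^{-n})^*H$ and $(g^{-m})^*H$, for $H$ ample, then have the same endpoint, namely the class dual to $\nu_+$ \cite{AbbE}. So they stay at bounded distance, and $(f^{-n}g^m)^*H\cdot H$ is bounded for infinitely many pairs $(n,m)$.

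For each generator $P$ of $F[S]$, the corresponding functions $P\circ f^{-n}g^m$ have bounded poles and norms $\|P\|_v$. Evaluating at finitely many points of $\cP$ shows that they form a finite set. So two of the maps $f^{-n}g^m$ coincide, which gives a common iterate.
\end{proof}

\section{When the dynamical degree is not a power of \texorpdfstring{$p$}{p}}\label{s:tame}
\begin{prop}\label{p:tame}
If $f$ and $g$ have no common iterate and $\lambda$ is not a power of $p$, then $R_0\neq\Fb$.
\end{prop}

By \eqref{eq:escape} and Lemmas \ref{l:monomial} and \ref{l:move}, there is an element $h=f^mg_1f^{m'}$ that is regular at $o_+$, fixes $o_+$, and fixes neither $\nu_+$ nor $\nu_-$. Choose a nonconstant $A\in F[S]$ equal to $z^{m_0}$ times a $1$-unit.

\subsection{Irrational degree}
Suppose $\lambda\notin\Z$. As $h$ preserves $S$, the function $z^m\circ h$ is $c(m)z^{M'm}$ times a $1$-unit, for an integer matrix $M'$ and a homomorphism $c:\Z^2\to F^\times$. Put $m_+=\lim\lambda^{-n}M^nm_0$ and $b=\deg'(M'm_+)$.

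We have $b\neq0$. Otherwise $M'$ would share an irrational eigenline with $M$, and would commute with it. The values of $h_*\nu_+$ on $z_1,z_2$ would be proportional to those of $\nu_+$. These are rationally independent, so $h$ would fix $\nu_+$.

Choose numbers $r_v\geq0$, almost all zero, so that $K_v^-(r_v)$ and its image under $h$ lie in an invariant bidisc where the $1$-units attached to $f,h,A$ have modulus one. Apply Corollary \ref{c:BW} to $A\circ f^n\circ h$. By \eqref{eq:GH},
\[
\log|c(M^nm_0)|_v+\deg'(M'M^nm_0)\,H\leq\log\|A\|_v\quad\text{on }K_v^-(r_v).
\]
Dividing by $\lambda^n$ and passing to the limit gives $c_v+bH\leq0$, for constants $c_v$ with $\sum_vc_v=0$. Since $H\circ f^n\to0$, each $c_v$ is $\leq0$, hence zero. So $bH\leq0$ on $K_v^-(r_v)$.

Choose $m\in\Z^2$ with $\deg(m)>0$ and $b\deg'(m)>0$. Put $\Psi_n=z^{M^{-n}m}\circ f^n$. Then $|\Psi_n|\leq e^{\deg(m)G}$ on $K_v^-(\lambda^{-n}r_v)$, so $\log\|[\Psi_n]\|_v\leq\deg(m)\lambda^{-n}r_v$. Each $\Psi_n$ is $z^m$ times a $1$-unit. Since $z^m\OO_{X,o_+}$ has finite dimension modulo $\{\deg<0\}$, Proposition \ref{p:small} applies.

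\subsection{Integer degree}
Suppose $\lambda\in\Z$. Write $z\circ h$ as $cz^e$ times a $1$-unit. Put $A_i=A\circ f^i$ and $N_i=-m_0\lambda^i$. The numbers $\lc(A_i\circ h)=c^{-N_i}$ form a finite set, so $c$ is a root of unity. Consider the $1$-units
\[
U_i=c^{N_i}(A_i\circ h)/A_i^e.
\]
By Corollary \ref{c:BW} and \eqref{eq:exact}, $U_i$ is regular and $|U_i|\leq\|A\|_v$ on $K_v^-(\lambda^{-i}r_v(A))$. For almost all $v$ this gives $|U_i|\leq1$ on $K_v^-(0)$.

For any $v$ and $r>0$, we claim that $|U_i|\leq1$ on $K_v^-(r)$ for large $i$. By Lemma \ref{l:max} it is enough to consider $s\in K_v^-$ with $G(s)=r$. If $|U_i(s)|>1$, then $|A(f^ih(s))|$ is large. By \eqref{eq:attr}, if $i$ is large enough independently of $s$, the point $f^ih(s)$ lies in a small invariant bidisc at $o_+$. Then $|U_{i+j}(s)|=|U_i(s)|^{\lambda^j}$ is unbounded, a contradiction.

Let $\widehat\OO$ be the completion of the perfect closure of $\OO_{X,o_+}$ along the ideal generated by local coordinates. It maps continuously to $\widehat\cK$, and $f,h$ act on it. Let $q_i$ be the largest power of $p$ dividing $N_i$. We have $A_{i+1}/A_i^\lambda\equiv1$ modulo $z^{\lambda^{i-1}}$. Moreover $\lambda^i/q_i\to\infty$, because $\lambda$ is not a power of $p$. So the B\"ottcher function
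\[
\varphi=\lim_iz^{-1}(z^{N_i}A_i)^{1/N_i}\in z^{-1}\widehat\OO
\]
exists, where the roots are taken with value $1$ at $o_+$. It satisfies $\varphi\circ f=\varphi^\lambda$, and $U_i^{1/N_i}$ tends to $U=c\,(\varphi\circ h)/\varphi^e$.

We show that $U\neq1$ in $\widehat\cK$. Put $P=[\varphi]$ and $P'=[\varphi^e]$. The function $\varphi\circ f$ is the sum of an element of $\cK$ and an element of $\widehat\OO$. Hence $(\varphi-P)\circ f^i\in\widehat\OO$ for large $i$. Composing with $h$ shows that $(\varphi\circ h)^{\lambda^i}-P\circ f^i\circ h$ has degree $\leq0$. If $U=1$, it follows that
\[
P\circ f^i\circ h-c^{-\lambda^i}P'\circ f^i
\]
has degree $\leq0$, and so is constant. But $\nu_-(P'\circ f^i)\to0$, whereas $\nu_-(P\circ f^i\circ h)\to-\infty$ by \eqref{eq:escape}. This is a contradiction.

Finally, truncate the binomial series of $U_i^{1/N_i}-1$. This gives polynomials $\Phi_i$ in $(U_i-1)^{1/q_i}$, with coefficients in $\Fp$, that tend to $U-1$ in $\widehat\cK$. They are bounded by $1$ wherever $U_i$ is. Proposition \ref{p:decay} applies, and Proposition \ref{p:tame} is proved.

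\section{Chains of fibrations}\label{s:chains}
From now on $\lambda\in\Z$. Then $S$ can be completed by a chain of rational curves (\cite{AbbE}, see \cite[\S3.1]{AbbC}). As $R^\times=\kk^\times$, the chain $B_0+\dots+B_k$ can be taken \emph{standard}: $B_0^2=0$, $B_1^2=-1$ and $B_i^2\leq-2$ for $i\geq2$. We use the following results of \cite[\S\S1--3]{BD1}, summarised in \cite[\S1]{BD2}. They hold in every characteristic.
\begin{itemize}
\item The pencil $|B_0|$ gives a fibration $x:S\to\A^1$, for which $B_1$ is a section. We normalise it so that $R[1/x]=\kk[x^{\pm1},y]$, where $y$ restricts to a coordinate on $B_0\setminus B_1$.
\item Any two standard completions are joined by fibered modifications and reversions. A fibered modification keeps the fibration and the self-intersections. It changes $y$ to $\alpha y+b(x)$, with $\alpha\in\kk^\times$ and $b$ a Laurent polynomial of positive degree.
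\item A reversion is determined by its centre in $B_0\setminus B_1$, and its inverse is a reversion. It is resolved by blowing up the centre and then only nodes of the boundary, in a pattern fixed by the self-intersections.
\item In this resolution the new section meets $B_0$ exactly when $B_i^2=-2$ for all $i\geq2$. In that case reversions preserve $B_0$, and two reversions with different centres differ by a reversion.
\end{itemize}
Let $\mathcal G$ be the connected graph whose vertices are these fibrations and whose edges are given by reversions.

Let $(x,x')$ be an edge, and choose $y$ vanishing at the centre. The new section is the monomial divisor $|y|=|x|^{-a}$, for a rational number $a\in(0,1]$ that depends only on $x$. Let $n$ be its denominator. A general fibre of $x'$ meets the resolved boundary once, transversally, on this section. Hence $x'$ is a combination of monomials $x^iy^j$ with $i\leq aj$, its degree in $y$ is $n$, and its leading coefficient in $y$ is a constant times $x^{an}$. With $u^n=x$ and $\xi$ a constant multiple of $u^{an}y$, this reads
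\begin{equation}\label{eq:edge}
x'=\xi^n+\sum_{j<n}c_j(1/u)\,\xi^j,\qquad c_j\text{ polynomials}.
\end{equation}
The map $(x,x'):S\to\A^2$ is finite of degree $n$. By symmetry, $n$ is the same for all edges.

For two neighbours $x_\pm$ of $x$ we get
\begin{equation}\label{eq:triple}
\xi_+=\alpha\xi_-+P(u),\qquad\alpha\in\kk^\times,\quad P\in u^{an}\kk[u^{\pm n}].
\end{equation}
Let $d=\deg P$. If $d\leq1$, both reversions start from the same completion. Then either $x_\pm$ are the same vertex, or $a=1/n$ and $x_-,x,x_+$ form a triangle. A path is \emph{reduced} if $d\geq2$ at each interior vertex. Note that $d$ is then prime to $n$.

Let $\LL\supset\kk$ be a complete algebraically closed field in which $\kk$ is trivially valued. Consider a point of $S(\LL)$ \emph{at infinity}, meaning that some element of $R$ has modulus $>1$ there. Along a reduced path $(x_j)$, equations \eqref{eq:edge} and \eqref{eq:triple} give
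\begin{equation}\label{eq:growth}
|x_j|\geq|x_{j-1}|\ \Longrightarrow\ |x_{j+1}|=|x_j|^{d_j}>|x_j|>1.
\end{equation}
We then say that the point \emph{escapes} along the path. In particular no reduced path is closed. Also, $d\leq1$ is an equivalence relation on the neighbours of a vertex. So $\mathcal G$ is a tree of complete graphs, and its geodesics are the reduced paths. A point at infinity escapes in at least one direction along any bi-infinite geodesic.

An automorphism that fixes a vertex, or a maximal complete subgraph with at least three vertices, fixes the divisorial valuation of a curve $B_1$ or $B_0$. So a loxodromic $f$ has an axis $(x_j)_{j\in\Z}$, with $x_{j+\ell}=x_j\circ f$. Conversely, an automorphism with such an axis has dynamical degree $d_0\cdots d_{\ell-1}$. Indeed $x_j$ has degree $nd_{i+1}\cdots d_{j-1}$ on the fibres of $x_i$, and $(x_{-1},x_0)$ is finite.

\begin{lemme}\label{l:pingpong}
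Suppose that $f,g$ have no common iterate, and let $\mathbf e=(x_{-1},x_0)$. For large $m$ put $f_1=f^{2m}$ and $f_2=f^mg_1f^m$. For $i=1,2$ there is a reduced path starting with the edge $\mathbf e$ and ending with $\mathbf e\circ f_i$. Neither path is an initial segment of the other.
\end{lemme}
\begin{proof}
By \eqref{eq:escape}, $\nu_-$ is the only valuation that does not escape towards the forward end of the axis. Likewise $\nu_+$ corresponds to the backward end. By Lemma \ref{l:move}, the lines $(x_j)$ and $(x_j\circ g_1)$ have no end in common. Take the geodesic from the backward end of the first to the forward end of the second. For large $m$ it contains $\mathbf e\circ f^{-m}$ and $\mathbf e\circ f^mg_1$, and it leaves the axis before reaching $\mathbf e\circ f^mg_1$ or $\mathbf e\circ f^m$. Compose with $f^m$.
\end{proof}

\section{When the dynamical degrees are powers of \texorpdfstring{$p$}{p}}\label{s:wild}
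In this section we assume that all the $d_j$ on the two paths of Lemma \ref{l:pingpong} are powers of $p$. In particular $p\nmid n$.

\begin{prop}\label{p:wild}
Either $R_0\neq\Fb$, or $S$ is the quotient of $\G_a^2$ by a diagonal action of $\mu_n$ and $f_1,f_2$ lift to compositions of group automorphisms and translations.
\end{prop}

\subsection{The critical scale}
Solving \eqref{eq:edge} gives $\xi=u'+E(1/u,1/u')$, where $u'^n=x'$ and $E$ is a power series. So the pairs $(u,u')$ with $|u|,|u'|>1$ parametrise the points with $|x|,|x'|>1$. Each point has $n$ such \emph{lifts}, permuted by $\mu_n$, which acts faithfully on $u$ and on $u'$. Exchanging $x$ and $x'$ gives the same parametrisation up to a constant root of unity, which we absorb in $\xi$. Thus \eqref{eq:triple} becomes a $\mu_n$-equivariant recurrence
\begin{equation}\label{eq:rec}
u_{j+1}=P_j(u_j)+\alpha_ju_{j-1}+E_j(1/u_{j-1},1/u_j,1/u_{j+1}),\qquad u_j^n=x_j.
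\end{equation}
Here $P_j$ is a polynomial of degree $d_j$, $\alpha_j\neq0$, and $E_j$ is a power series without constant term. Every word in $f_1,f_2$ gives a reduced path by concatenation. Only finitely many triples $(P_j,\alpha_j,E_j)$ occur along these paths. Let $d_*=\max d_j$.

Write $b(e)=p^{v_p(e)}$. Define
\[
\rho=\max\frac{e-b(e)}{d_j-b(e)}\in[0,1),\qquad\beta=\frac{n-1+\rho}{n}.
\]
The maximum is over the monomials $u^e$ with $0<e<d_j$ that occur in some $P_j$, and it is $0$ if there is none. So $\rho=0$ exactly when every $P_j-P_j(0)$ is additive. The numbers $\rho,\beta$ have a common denominator $N$ prime to $p$.

For the rest of this section we change notation and put $f=(f_1f_2)^k$ and $h=(f_2f_1)^k$. We choose $k$ so that Proposition \ref{p:completion} holds for $f$ and $\lambda\equiv1\pmod N$. The paths of $f$ and $h$ diverge, and each of them involves all the $P_j$.

\begin{lemme}\label{l:scale}
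For small $\eta>0$ the following holds. Let $(u_j)$ and $(u_j+\delta_j)$, $j\geq j_0-1$, solve \eqref{eq:rec}, with $1<|u_{j_0-1}|\leq|u_{j_0}|\leq|u_{j_0-1}|^{d_*}$. Let $\rho\leq\sigma\leq\rho+\eta$, and suppose that $|\delta_j|\leq|u_j|^\sigma$ for $j=j_0-1,j_0$. Then:
\begin{enumerate}
\item $|\delta_j|\leq|u_j|^\sigma$ for all $j$.
\item For a suitable choice of roots, $w_j=\delta_j/u_j^\rho$ satisfies
\[
|w_{j+1}-\phi_j(w_j)-\alpha'_jw_{j-1}|\leq|u_j|^{-\eta}\qquad(j\geq j_0).
\]
Here $\phi_j$ is an additive polynomial of degree $d_j$ that depends only on $P_j$. If $\rho=0$, then $\phi_j=P_j-P_j(0)$ and $\alpha'_j=\alpha_j$. If $\rho>0$, then $\alpha'_j=0$, and $\phi_j$ is not a monomial when $P_j$ attains $\rho$.
\end{enumerate}
\end{lemme}
\begin{proof}
For $b=b(e)$ and $|\delta|<|u|$ we have
\[
|(u+\delta)^e-u^e-(e/b)u^{e-b}\delta^b|\leq|u|^{e-2b}|\delta|^{2b}.
\]
For the monomials of $P_j$ we have $e-b+b\sigma\leq d_j\sigma$. The variation of $E_j$ is at most the maximum of $|\delta_i|/|u_i|^2$ over $|i-j|\leq1$. This proves (1) by induction.

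Let $c_j$ be the leading coefficient of $P_j$, and fix a root $c_j^\rho$. Choose the roots so that $u_{j+1}^\rho=c_j^\rho(u_j^\rho)^{d_j}(1+O(1/u_j))$, and divide the equation for $\delta_{j+1}$ by this quantity. Each monomial with $e-b=\rho(d_j-b)$, including $e=d_j$, contributes a nonzero constant times $w_j^b$. These terms form $\phi_j$. For $\sigma=\rho$ every other term is bounded by a fixed negative power of $|u_j|$, except $\alpha_jw_{j-1}$ when $\rho=0$. This persists for $\sigma\leq\rho+\eta$ if $\eta$ is small.
\end{proof}

\subsection{A relation below the critical scale}
Let $(x_j)_{j\in\Z}$ be the axis of the new map $f$, and let $\ell$ be its period. Take for $\LL$ an extension of $(\kk(S),e^{\deg})$, and let $s\in S(\LL)$ be the tautological point. It escapes forwards along every edge of the axis. Fix a lift of $s$. For a word $\gamma$ in $f,h$, continue this lift along the path of $\gamma$ and then along the ray $(x_j\circ\gamma)_{j\geq0}$. This gives roots $u_j^\gamma$ of $x_j\circ\gamma$. Their moduli depend only on $j$ and on the length of $\gamma$.

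\begin{lemme}\label{l:relation}
There are a set $I$ of words of the same length $t$, an element $\gamma_0\in I$, and coefficients $c_\gamma\in\Fp^\times$ with $\sum_Ic_\gamma=0$, such that, with $Q_j=\sum_Ic_\gamma\,x_j\circ\gamma$,
\[
|u_j^\gamma-u_j^{\gamma_0}|\leq|u_j^{\gamma_0}|^{\rho+\eta}\quad\text{and}\quad|Q_j|<|x_j\circ\gamma_0|^\beta\qquad(\gamma\in I,\ j=0,1).
\]
\end{lemme}
\begin{proof}
Fix $j\in\{0,1\}$. Let $V$ be the $\Fp$-span of the functions $x_j\circ\gamma$, where $\gamma$ has length $t$, and let $Y=x_j\circ f^t$. The poles of elements of $V$ have order at most $C^t$. We count the degrees that occur in $V$.

Consider the point of $S$ over $\kk((1/\tau))$ with lift $(u_{-1},u_0)=(\tau,\tau)$, and its image $s_J$ under $f^J$. By \eqref{eq:escape} and Lemma \ref{l:monomial}, there is $J=O(t)$ such that the $\tau$-degree of $Q(s_J)$ is a fixed positive multiple of $\deg Q$ for all $Q\in V$. Put $W=Q(s_J)/Y(s_J)^\beta$. This is a Laurent series in $\tau^{-1/N}$. Let $\alpha$ be its degree.

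Replace $\tau$ by $\tau+\delta$, with $|\delta|\leq|\tau|^\rho$. By Lemma \ref{l:scale}(1), each $x_j\circ\gamma$ varies by at most $|Y|^\beta$. Hence $|W(\tau+\delta)-W(\tau)|\leq1$. Suppose $\alpha>0$ and let $b=b(\alpha)$. Since $\binom\alpha b\neq0$ in $\Fp$, the coefficient of $\delta^b$ has degree $\alpha-b$. So $\alpha-b+\rho b\leq0$, and $\alpha=ip^k/N$ with $1\leq i\leq N$ and $k\geq0$.

It follows that $V$ has $O(t)$ degrees that are $\geq\beta\deg Y$, and $O(1)$ degrees that are $>(\beta+\eta/n)\deg Y$. By Corollary \ref{c:BW}, each degree contributes a bounded amount to $\dim_{\Fp}V$. The second count shows that the $2^t$ words fall into boundedly many classes, within which the first inequality of the lemma holds up to roots of unity. We subdivide the classes according to these roots. The first count shows that the remaining requirements are $O(t)$ linear conditions on the $c_\gamma$. For large $t$ they have a nonzero solution supported in the largest class. Let $I$ be its support.
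\end{proof}

A quantity depending on $m$ is \emph{negligible} if it is $O(e^{-c\lambda^m})$ for some $c>0$. Put
\[
\epsilon_j=(u_j^{\gamma_0})^{-\rho}\sum_Ic_\gamma(u_j^\gamma-u_j^{\gamma_0}).
\]
For small $\eta$, expanding the $n$-th powers gives
\begin{equation}\label{eq:eps}
\Big|\epsilon_j-\frac{Q_j}{n\,(x_j\circ\gamma_0)^\beta}\Big|\leq|u_j^{\gamma_0}|^{-\eta}.
\end{equation}
As $c_\gamma\in\Fp$, the sequence $(\epsilon_j)$ satisfies the estimate of Lemma \ref{l:scale}(2). Hence $|\epsilon_j|<1$ for all $j\geq0$.

Put $\boldsymbol\epsilon_m=\epsilon_{m\ell}$ if $\rho>0$, and $\boldsymbol\epsilon_m=(\epsilon_{m\ell},\epsilon_{m\ell+1})$ if $\rho=0$. Composing over one period gives an additive map $\phi$ such that $\boldsymbol\epsilon_{m+1}-\phi(\boldsymbol\epsilon_m)$ is negligible. If $\rho>0$, then $\phi$ is a polynomial of degree $\lambda$ whose lowest term has degree $b<\lambda$. If $\rho=0$, then $\phi$ is a product of additive H\'enon maps, and we put $b=1$. In both cases $\phi$ is a bijection of the open unit ball and $|\phi(y)|=|y|^b$. So the limit $\tilde\epsilon=\lim\phi^{-m}(\boldsymbol\epsilon_m)$ exists, and
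\begin{equation}\label{eq:shadow}
\boldsymbol\epsilon_m-\phi^m(\tilde\epsilon)\text{ is negligible}.
\end{equation}

\subsection{A nonzero remainder}
We assume $\tilde\epsilon\neq0$ and prove that $R_0\neq\Fb$.

\begin{lemme}\label{l:approx}
There are numbers $C_v\geq1$ and $r_v\geq0$, almost all equal to $1$ and $0$ respectively, with the following property. Fix $a\in\Fp[T]$, and let $y$ be a coordinate of $a(\phi)\phi^m(\tilde\epsilon)$. There is $\Phi\in F(S)$, regular and bounded by $C_v$ on $K_v^-(\lambda^{-m}r_v)$, such that $\Phi-y^N$ is negligible.
\end{lemme}
\begin{proof}
Up to a negligible error, $y=\sum_ia_i\epsilon_{j+i\ell}$ with $j=m\ell$ or $m\ell+1$. Let $Y=x_j\circ f^t/\lc(x_j)$. Along any of our paths we have $u_{i+1}=c_iu_i^{d_i}(1+O(1/u_i))$. As the $d_i$ are powers of $p$, it follows that $u_i$ is a constant times a power of $u_0$, up to a factor $1+O(|u_i|^{-1/d_*})$. Therefore $x_{j+i\ell}\circ\gamma_0$ equals $\lc(x_{j+i\ell}\circ\gamma_0)\,Y^{\lambda^i}$, up to a negligible relative error.

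These leading coefficients form a finite set, by Corollary \ref{c:BW}. So \eqref{eq:eps} shows that $y$ equals
\[
\sum_ic_i'\,Q_{j+i\ell}\,(Y^\beta)^{-\lambda^i}
\]
up to a negligible error, with the $c'_i$ in a fixed finite set that we may assume lies in $F$. Let $\Phi$ be the $N$-th power of this sum. It is rational because $\lambda\equiv1\pmod N$. We have $\deg Q_{j+i\ell}<\beta\lambda^i\deg Y$ and $\|Q_{j+i\ell}\|_v\leq\max(\|x_0\|_v,\|x_1\|_v)$. The bound now follows from Corollary \ref{c:BW} and \eqref{eq:exact}.
\end{proof}

Let $\mathcal M\subset\LL$ be the closed span, over the perfect closure of $F$, of the $p^i$-th powers ($i\geq0$) of the coordinates of $\tilde\epsilon$. It contains all the elements $y$ above. It has finite dimension modulo any ball around $0$. The subspace $\mathcal M^p$ of $p$-th powers is closed and of finite codimension, so it contains all sufficiently small elements of $\mathcal M$. Hence every nonzero $y\in\mathcal M$ can be written $y=\bar y^{\,q}$, where $q$ is a power of $p$, $\bar y\in\mathcal M$, and $|\bar y|$ lies in a fixed finite subset of $(0,1)$.

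We claim that there are nonzero elements $y_i\to0$ as in Lemma \ref{l:approx}, with $m_i\to\infty$ and with approximations $\Phi_i$ such that $\log|\Phi_i-y_i^N|/\log|y_i|\to\infty$. If $b>1$, take $a=1$ and use $b<\lambda$.

If $b=1$, then $\phi$ is an isometry and $m_i$ can be chosen as large as we like. So it suffices to find arbitrarily small nonzero elements in $\Fp[\phi]\tilde\epsilon$. This group is infinite. Indeed, for $a\neq0$ the kernel of $a(\phi)$ is a proper $\phi$-invariant subgroup, hence a finite set of $\kk$-points, and it does not contain $\tilde\epsilon$.

It remains to see that $\Fp[\phi]\tilde\epsilon$ is finite modulo every ball. Only finitely many norms occur outside a ball. Take elements of norm $e^{-\kappa}$ at mutual distance $e^{-\kappa}$, and apply $\phi^m$ with $m$ large. For a coordinate $y$ of modulus $e^{-\kappa}$, the element $y^N$ has the same leading term as $\Phi$. By Lemma \ref{l:max}(1) and \eqref{eq:exact}, $|\lc\Phi|_v\leq C_ve^{r_v}$. So $\lc\Phi$ lies in a fixed finite set, which bounds the number of elements taken. The claim follows.

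Write $y_i=\bar y_i^{\,q_i}$ and pass to a subsequence on which $|\bar y_i|$ is constant. Then $q_i\to\infty$ and $\Phi_i^{1/q_i}-\bar y_i^{\,N}\to0$. The functions $\Phi_i^{1/q_i}$ are bounded by $C_v^{1/q_i}$ on $K_v^-(\lambda^{-m_i}r_v)$. Proposition \ref{p:decay} gives $R_0\neq\Fb$.

\subsection{A zero remainder: restriction to a line}
From now on $\tilde\epsilon=0$. By \eqref{eq:eps} and \eqref{eq:shadow}, the quotient $Q_{m\ell}/(x_{m\ell}\circ\gamma_0)^\beta$ is negligible at $s$.

This estimate holds on a neighbourhood of $s$ in $S(\LL)$, because all points close to $s$ induce the same valuation on $R$. To see this, solve \eqref{eq:rec} backwards along the axis. If $|\delta_j|,|\delta_{j+1}|\leq\tau$ and $\tau|u_{j+1}|\leq1$, then $|\delta_{j-1}|\leq\tau|u_{j+1}|$. The product $\prod_{j\leq1}|u_j(s)|$ converges. So a point close to $s$ gives the same values $|x_j|$, and it does not escape towards the backward end. It therefore induces $\nu_+$.

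Let $x$ be any vertex of $\mathcal G$. Let $\Lambda$ be the fibre of $x$ through $s$, viewed as a Berkovich affine line over $\LL$ with coordinate $\xi$. For $\gamma\in I$, let $X_{\gamma,m}$ be the restriction of $x_{m\ell}\circ\gamma$ to $\Lambda$. For large $m_0$ put
\[
D_\gamma=\{|X_{\gamma,m_0}|\leq|x(s)|\}.
\]
This is a finite union of closed discs. By \eqref{eq:growth}, points outside $D_\gamma$ escape along the ray $(x_j\circ\gamma)_{j\geq m_0\ell}$. As $m_0$ grows, $D_\gamma$ decreases to the set of points that never escape along it. The rays have distinct ends, so for large $m_0$ the $D_\gamma$ are pairwise disjoint and avoid $s$.

Let $\Omega$ be their complement. Extracting $nN$-th roots of the $X_{\gamma,m_0}$ gives a connected abelian cover $\widetilde\Omega\to\Omega$ of degree prime to $p$. Fix $\tilde s\in\widetilde\Omega$ above $s$. For $m\geq m_0$ and $j\geq m_0\ell$, the chosen values of $X_{\gamma,m}^\beta$ and $u_j^\gamma$ at $\tilde s$ extend to analytic functions on $\widetilde\Omega$.

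\begin{lemme}
We have $\rho=0$.
\end{lemme}
\begin{proof}
Suppose $\rho>0$, and take $x=x_0$. For small $\delta\in\LL$ put
\[
W_{\gamma,m}=\frac{X_{\gamma,m}(\xi+\delta)-X_{\gamma,m}(\xi)}{X_{\gamma,m}(\xi)^\beta}.
\]
We choose the roots so that $X_{\gamma,m}^\beta/X_{\gamma_0,m}^\beta-1$ is negligible near $\tilde s$. The Galois group acts on $W_{\gamma,m}$ by a character $\chi_\gamma$ that does not depend on $m$.

These characters are pairwise distinct. Indeed $X_{\gamma,m_0}$ has degree $np^k$ for some $k$, and $\beta np^k=(n-1+\rho)p^k$ is not an integer. So some disc of $D_\gamma$ contains a number $n'$ of its zeros with $\beta n'\notin\Z$. That disc contains no zero of the other $X_{\gamma',m_0}$.

Fix a connected, relatively compact open subset of $\widetilde\Omega$ containing the fibre over $s$. There is $\tau>0$ such that $|W_{\gamma,m}|\leq1$ on this set for $|\delta|\leq\tau$ and $m\geq m_0$, by Lemma \ref{l:scale}(1). After decreasing $\tau$, the sum $\sum_Ic_\gamma W_{\gamma,m}$ is negligible on a disc around $\tilde s$. By Harnack's inequality for the nonpositive subharmonic function $\log|\sum_Ic_\gamma W_{\gamma,m}|$, the sum is negligible at every point above $s$. Projecting onto $\chi_\gamma$ shows that $W_{\gamma,m}(\tilde s)$ is negligible, uniformly for $|\delta|\leq\tau$.

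On the other hand $W_{\gamma,m}(\tilde s)$ is a polynomial in $\delta$. The logarithm of its Gauss norm is a convex function of $\log|\delta|$. Apply Lemma \ref{l:scale} along the path of $\gamma$ followed by its ray, starting from $\delta_0=0$ and $|\delta_1|=|\delta|$. For $|\delta|=|u_1|^\rho$ the convex function is $\leq0$. For $|\delta|=|u_1|^\sigma$ with $0<d_*(\rho-\sigma)<\eta$, part (2) gives inductively $|w_{j+1}|=|\phi_j(w_j)|$, so the function is $\geq-Cb^m$. By convexity it is $\geq-C'b^m$ at radius $\tau$. Since $b<\lambda$, this is a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{p:wild}}
Now every $P_j-P_j(0)$ is additive. The recurrence
\begin{equation}\label{eq:exactrec}
\tilde u_{j+1}=P_j(\tilde u_j)+\alpha_j\tilde u_{j-1}
\end{equation}
preserves distances $<1$ between pairs of consecutive terms. So every escaping solution of \eqref{eq:rec} along the axis is asymptotic to a unique solution $(\tilde u_j)$ of \eqref{eq:exactrec}. Where $|u_{j+1}|>|u_j|>1$, both $\tilde u_j-u_j$ and $\tilde u_{j+1}-u_{j+1}$ have modulus at most $1/|u_j|$. They are power series in $1/u_j$ and $u_j/u_{j+1}$ with coefficients in $\kk$. Moreover $\tilde u_j/u_j$ is $\mu_n$-invariant.

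Since $\tilde\epsilon=0$, we have $\sum_Ic_\gamma\tilde u_j^\gamma=0$ near $\tilde s$, hence on $\widetilde\Omega$. Fix $\gamma\in I$. Near a disc of $D_\gamma$, all branches of the other terms are analytic on a slightly larger disc. So $\tilde u_j^\gamma$ is single-valued on an annulus around the disc, and extends across it. For $j=m_0\ell$, this shows that $n$ divides the number of zeros of $X_{\gamma,m_0}$ in each disc. Thus $X_{\gamma,m_0}$ has an $n$-th root on $\Lambda\setminus D_\gamma$. It follows that every $\tilde u_j^\gamma$ is an entire function on $\Lambda$.

Take $x=x_j\circ\gamma$ with $j\geq0$, and transport this by $\gamma$. We find a fibre of $x_j$, with $|x_j|>1$, on which $\tilde u_j$ and $\tilde u_{j+1}$ are entire. On this fibre $u_j$ is constant and $u_{j+1}=\xi+O(1)$. By Liouville's theorem, $\tilde u_j$ and $\tilde u_{j+1}-\xi$ are constant on it.

So the series giving $\tilde u_j$ does not involve $u_{j+1}$. By $\mu_n$-invariance, $\tilde u_j^n-x_j$ is a power series in $1/x_j$. For $j\geq1$ it is also a polynomial in $\xi$ on a fibre of $x_{j-1}$, so it is constant. By periodicity,
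\[
\tilde u_j^n=x_j+c_j,\qquad c_j\in\kk,\ j\in\Z.
\]

By \eqref{eq:exactrec}, the polynomial ring $\widetilde R=\kk[\tilde u_0,\tilde u_1]$ contains every $\tilde u_j$. It is Galois over $\kk[x_0,x_1]$, with group $\mu_n^2$. The element $x_2=(P_1(\tilde u_1)+\alpha_1\tilde u_0)^n-c_2$ has at least $n$ conjugates. As $(x_0,x_1)$ has degree $n$, we get $\kk(S)=\kk(x_0,x_1,x_2)$. By normality, $R=\widetilde R^{\mu_n}$.

If $n>1$, the fibre $x_j=-c_j$ is multiple, so $c_j=0$. Let $\gamma$ be $f_2$ or $f_1f_2$. The edge $\mathbf e\circ\gamma$ lies on the axis, say $\mathbf e\circ\gamma=(x_{i-1},x_i)$. So $\gamma^*$ extends to $\widetilde R$ and sends $(\tilde u_{-1},\tilde u_0)$ to $(\tilde u_{i-1},\tilde u_i)$, up to roots of unity if $n>1$ and up to additive constants if $n=1$. By \eqref{eq:exactrec}, this is a group automorphism of $\G_a^2$ followed by a translation. Proposition \ref{p:wild} is proved.

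\section{Proof of the main theorems}\label{s:proofs}
\subsection{Proof of Theorem \ref{A}}
Assertions (1) and (2) are equivalent by \cite{AbbR}.

\emph{(1) implies (3).} If $S=\G_m^2$, translate a common periodic point to $(1,1)$. The translation parts of $f$ and $g$ are then torsion, so both maps are defined over $\Fb$.

Otherwise, assume that $f,g$ have no common iterate and are not of constant type. Then $R_0=\Fb$, by Lemma \ref{l:R0}. By Proposition \ref{p:tame}, $\lambda_1(f)$ is a power of $p$, so Lemma \ref{l:pingpong} provides $f_1$ and $f_2$. The maps $f_1f_2$ and $f$ have different axes, hence no common iterate. Applying Proposition \ref{p:tame} to them shows that $\lambda_1(f_1f_2)=\prod d_j$ is a power of $p$.

Proposition \ref{p:wild} now gives a quotient map $\pi:\G_a^2\to S$ along which $f^{2m}$ and $f_2f_1^{-1}=f^mg_1f^{-m}$ lift. Replace $\pi$ by $f^{-m}\circ\pi$. Then iterates of $f$ and $g$ lift to maps $\tilde f,\tilde g$ that are group automorphisms up to translations. If $n>1$ they fix the origin, which is the only fixed point of $\mu_n$. If $n=1$, move the origin to a common periodic point and iterate. In both cases $\tilde f$ and $\tilde g$ become group automorphisms.

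They are loxodromic and have a dense set of common periodic points, so \S\ref{s:heights} applies to them. For $0\leq i,j\leq t$, the coordinates of $\tilde g^{\,i}\circ\tilde f^j$ are additive polynomials of degree at most $C^t$. They span a $\kk$-space of dimension $O(t)$, on which $\deg$ takes $O(t)$ values. By Corollary \ref{c:BW}, their $\Fp$-span has dimension $O(t)$ as well. There are $(t+1)^2$ such maps, so a relation \eqref{eq:relation} exists for large $t$.

\emph{(3) implies (1).} This is clear for a common iterate. For a pair of constant type, every point above $S_0(\Fb)$ is periodic for both maps.

For a pair of additive type, write \eqref{eq:relation} as $\sum_{i\leq k}\tilde g^{\,i}\circ a_i(\tilde f)=0$, with $a_i\in\Fp[T]$ and $a_k\neq0$. The map $\tilde f$ is conjugate to a product of H\'enon maps. By B\'ezout's theorem, as in \cite{FM}, $\tilde f^m-1$ is an isogeny of degree $\lambda_1(\tilde f)^m$. The polynomials $b_m=(T^m-1)/(T-1)$, for $m$ prime, are pairwise coprime. So for large primes $m$, the isogeny $b_m(\tilde f)$ is separable of degree $>1$, and $a_k(\tilde f)$ is bijective on its kernel $Z_m$.

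The finite group $\sum_{i<k}\tilde g^{\,i}(Z_m)$ then contains $Z_m$ and is $\tilde g$-invariant. Hence $Z_m$ consists of common periodic points. The union of the $Z_m$ is infinite and $\tilde f$-invariant. It is Zariski dense because $\tilde f$ has no invariant curve. \qed

\subsection{Proof of Theorem \ref{B}}
\begin{lemme}\label{l:mult}
If a loxodromic pair $(f,g)$ is of constant type, the multipliers of $f$ at its smooth periodic points lie in $\Fb$.
\end{lemme}
\begin{proof}
Fix an absolute value on $\kk$. Consider the set of points of $S$ where all elements of $\OO(S_0)$ have modulus $\leq1$. It is open, bounded and $f$-invariant. It contains $\Per(f)$, because the periodic points of $f_0$ are defined over $\Fb$. By the Cauchy estimates, the differentials of the $f^m$, $m\in\Z$, are bounded at a smooth periodic point. So its multipliers have modulus $1$ for every absolute value.
\end{proof}

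For a pair of additive type, $S$ is a cyclic quotient of $\A^2$. Moreover all iterates of $\tilde f$ have degree a power of $p$. Since $\lambda_1(f)$ is an integer or an algebraic unit, it is then a power of $p$. The hypotheses of Theorem \ref{B} therefore exclude both exceptional types, and Theorem \ref{A} concludes the proof. \qed

\end{document}
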